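# Minimal surfaces of constant curvature in complex space forms and compact symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the minimal surfaces of constant Gaussian curvature in $\mathbb{CP}^n$ and $\mathbb{CH}^n$ for every $n$. The result is local and makes no assumption on the Kähler angle. We also prove that no open piece of the hyperbolic plane has a minimal isometric immersion into a compact symmetric space. For spheres this is a theorem of Bryant.

## 1. Introduction

Minimal surfaces of constant curvature $K$ in real space forms were classified by Bryant [Br], after work of Borůvka, Calabi, Wallach, Kenmotsu and others. In particular, $K<0$ does not occur in a round sphere, even locally. In 1987 Bando and Ohnita [BO] posed the same classification problem in complex space forms; see also the survey [K2]. The main known results are the following.

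* Calabi [C] treated holomorphic curves.
* Bando–Ohnita [BO] and Bolton–Jensen–Rigoli–Woodward [BJRW] treated immersions of the whole sphere. A linearly full minimal immersion $S^2\to\mathbb{CP}^m$ of constant curvature is congruent to the $k$-th Frenet line $\varphi_{m,k}$ of the Veronese curve, for some $0\le k\le m$.
* Ohnita [O] solved the problem under the extra assumption that the Kähler angle is constant. In particular, a flat minimal surface in $\mathbb{CP}^n$ with constant Kähler angle is totally real and is one of the surfaces of Kenmotsu [K1] in (2) below.
* Kenmotsu and Masuda [KM] removed the assumption on the angle when $n=2$.

Recent work on other compact symmetric targets, such as [JJ] and [PR], concerns two-spheres. To my knowledge the classification for $n\ge3$ has remained open, including the question whether $K<0$ occurs in $\mathbb{CP}^n$.

**Theorem A.** *Let $M$ be a connected immersed minimal surface of constant curvature $K$, not necessarily complete, in $\mathbb{CP}^n$ or $\mathbb{CH}^n$ with holomorphic sectional curvature $\pm4$. Then its Kähler angle is constant, and $M$ is locally congruent to one of the following.*

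1. *A Veronese sphere $\varphi_{m,k}$ in $\mathbb{CP}^m\subset\mathbb{CP}^n$, with $K=4/(m+2k(m-k))$.*
2. *A flat totally real surface $z\mapsto[r_je^{\mu_jz-\bar\mu_j\bar z}]_{0\le j\le n}$ in $\mathbb{CP}^n$, where $r_j\ge0$, $|\mu_j|=1$, $\sum r_j^2=1$ and $\sum r_j^2\mu_j=\sum r_j^2\mu_j^2=0$.*
3. *A totally geodesic $\mathbb{CH}^1$ or $\mathbb{RH}^2$ in $\mathbb{CH}^n$.*

The exclusion of $K<0$ in $\mathbb{CP}^n$ is a special case of the next theorem.

**Theorem B.** *Let $X$ be a Riemannian symmetric space of nonnegative curvature, for example any compact symmetric space. A harmonic map with constant energy density from a connected open subset of the hyperbolic plane to $X$ is constant. In particular, $X$ contains no minimal surface of constant negative curvature.*

Finite dimensionality is essential, since the hyperbolic plane embeds holomorphically and isometrically in $\mathbb{CP}^\infty$ [C].

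**Theorem C.** *Let $X$ be a Riemannian symmetric space or a Lie group with a left-invariant metric. Every germ of a harmonic map with constant energy density from $S^2$, $\mathbb R^2$ or $H^2$ to $X$ extends to the whole space form. The same holds for minimal isometric immersions.*

**Method.** The strategy comes from Arezzo, Li and Loi [ALL], who excluded Ricci-flat Kähler submanifolds of $\mathbb{CP}^N$. They use the Gauss equation to turn intrinsic curvature control into compactness of the space of pointed immersions. They then move the base point to infinity and obtain a more special immersion, which Calabi's theorem forbids. Hulin's extension theorem [H] makes their result local, and Theorem C plays that role here.

In [ALL] the limit is special because it splits. In negative curvature we need a replacement for the splitting theorem, and this is the main new step. Higher Gauss equations put each solution in a finite-dimensional real algebraic family. Together with compactness, this lets us make the natural holomorphic differentials vanish in a limit at infinity (Proposition 4.1).

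We write $\partial=\partial/\partial z$, $\mathbb D=\{|z|<1\}$ and $p=1-|z|^2$. We use standard facts on semialgebraic sets [BCR]: semialgebraic maps preserve semialgebraicity and do not raise dimension, and real Zariski closure preserves dimension.

## 2. Two classical tools

The first is polarization, in the tradition of Calabi and Umehara.

**Lemma 2.1.** *Let $x:U\to\mathbb C^m$ be holomorphic on a connected open set $U\subset\mathbb C$, and let $Z$ be the Zariski closure of $x(U)$. Let $P$ be a polynomial with $P(x(z),\overline{x(z)})=0$ on a nonempty open subset of $U$.*

*(a) $P(\xi,\bar\xi)=0$ for all $\xi\in Z$.*

*(b) If $x_1(z)=z$ and $R$ is a polynomial with $R\circ x\not\equiv0$, there is $\xi\in Z$ with $|\xi_1|=1$ and $R(\xi)\ne0$.*

*Proof.* By the identity theorem, $P(x(z),\overline{x(w)})=0$ on $U\times U$. Taking Zariski closures in each variable in turn gives (a). The image of $Z\setminus\{R=0\}$ under $\xi_1$ is constructible and infinite, hence cofinite in $\mathbb C$. This gives (b). ∎

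We get the following version of Calabi's theorem; compare [HY].

**Corollary 2.2.** *Let $t_i>0$ and $\kappa>0$. There is no finite collection of holomorphic maps $f_i:\mathbb D\to\mathbb C^{n_i}\setminus\{0\}$ with $\sum t_i\,\partial\bar\partial\log|f_i|^2=\kappa/p^2$.*

*Proof.* The equation reads
$$p^2\sum_it_i\big(|f_i|^2|f_i'|^2-|\langle f_i',f_i\rangle|^2\big)\prod_{j\ne i}|f_j|^4=\kappa\prod_j|f_j|^4 .$$
By Lemma 2.1, applied to $(z,f_i,f_i')$, it holds at a point where $p=0$ and all $f_j\neq0$. This is absurd. ∎

The second tool is the Grassmannian model [PS, Ch. 7], [S]. Let $H_+\subset L^2(S^1,\mathbb C^n)$ be the Hardy space.

**Lemma 2.3.** *Let $U=\mathbb C$ or $\mathbb D$. Let $\Phi:U\times S^1\to U(n)$ be smooth, with $\Phi^{-1}\partial\Phi=\lambda^{-1}B_{-1}(z)+B_0(z)$ for $\lambda\in S^1$. There is a nowhere zero holomorphic map $f$ from $U$ to a Hilbert space with*
$$\partial\bar\partial\log|f|^2=\operatorname{tr}B_{-1}B_{-1}^* .$$
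*If $\Phi$ is a Laurent polynomial in $\lambda$ of bounded degree, the space can be taken finite-dimensional.*

*Proof.* The operator $\Phi^{-1}\bar\partial\Phi=-\lambda B_{-1}^*-B_0^*$ preserves $H_+$. So $z\mapsto\Phi H_+$ is a holomorphic curve in the restricted Grassmannian. Its derivative is unitarily equivalent to the map $H_+\to H_+^\perp$, $h\mapsto\lambda^{-1}B_{-1}h(0)$.

The Plücker embedding is holomorphic and pulls the Fubini–Study metric back to the Hilbert–Schmidt metric. Take for $f$ a holomorphic lift of the Plücker image; it exists because holomorphic line bundles on $U$ are trivial. In the Laurent polynomial case, $\lambda^mH_+\subset\Phi H_+\subset\lambda^{-m}H_+$ for a fixed $m$, so the curve lies in a finite-dimensional Grassmannian. ∎

## 3. The space of solutions

Let $G$ be a Lie group with a left-invariant metric, and let $V=\mathfrak g\otimes\mathbb C$. Write $X\cdot Y$ for the complex bilinear extension of the metric, and $|X|^2=X\cdot\bar X$. Write $\Gamma(X)Y$ for the Levi-Civita connection on left-invariant fields; each $\Gamma(X)$ is skew.

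For a map $\varphi$ into $G$ put $A=\varphi^{-1}\partial\varphi$, $D=\partial+\Gamma(A)$ and $\bar D=\bar\partial+\Gamma(\bar A)$. Then $\varphi$ is harmonic if and only if $\bar DA=0$, that is,
$$\bar\partial A=-\Gamma(\bar A)A,\qquad\text{equivalently}\qquad\partial\bar A=-\Gamma(A)\bar A.\tag{3.1}$$
Conversely, (3.1) implies the Maurer–Cartan equation, so a solution on a simply connected domain comes from a harmonic map. Harmonic maps between real analytic manifolds are real analytic.

In a standard coordinate on a space form, constant nonzero energy density means
$$|A|^2=e:=\kappa(1+\epsilon|z|^2)^{-2},\qquad\kappa>0,\quad\epsilon\in\{1,0,-1\}.\tag{3.2}$$

### 3.1. Extension and compactness

**Lemma 3.1.** *There is $C=C(G,\kappa)$ such that every formal solution $A=\sum A_{ij}z^i\bar z^j$ of (3.1) and (3.2) satisfies $|A_{ij}|\le C^{i+j+1}$.*

*Proof.* Treat $w=\bar z$ as an independent variable. Write $P\ll Q$ if the norm of each coefficient of $P$ is at most the corresponding coefficient of $Q$. Choose $M>0$ with $|\Gamma(X)Y|\le M|X||Y|$. Put
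$$f(z)=A(z,0),\qquad\alpha(z)=\sum_{m\ge1}\alpha_mz^m,\qquad\alpha_m=|A_{m-1,0}|/m.$$
The series
$$\mathsf A=\frac{\alpha'(z)}{1-M\alpha(z)-M\alpha(w)},\qquad\mathsf B=\frac{\alpha'(w)}{1-M\alpha(z)-M\alpha(w)}$$
satisfy $\partial_w\mathsf A=\partial_z\mathsf B=M\mathsf A\mathsf B$. Induction on total degree in (3.1) gives
$$A-f(z)\ll\mathsf A-\alpha'(z),\qquad\bar A-\bar f(w)\ll\mathsf B-\alpha'(w).$$
Let $h=\alpha/(1-2M\alpha)$. Since $(1-x-y)^{-1}\ll(1-2x)^{-1}(1-2y)^{-1}$, we obtain
$$e-f(z)\cdot\bar f(w)\ \ll\ \mathsf A\mathsf B-\alpha'(z)\alpha'(w)\ \ll\ h'(z)h'(w)-\alpha'(z)\alpha'(w).$$

Write $h=\alpha+\beta$ with $\beta=2M\alpha^2/(1-2M\alpha)$. The coefficient $\beta_m$ is a polynomial in $\alpha_1,\dots,\alpha_{m-1}$ with nonnegative coefficients. The coefficient of $(zw)^{m-1}$ in $e$ has modulus at most $\kappa m$. Comparing coefficients of $(zw)^{m-1}$ gives
$$\alpha_m^2\le\kappa+2\alpha_m\beta_m+\beta_m^2,\qquad\text{so}\qquad\alpha_m\le\sqrt\kappa+3\beta_m.$$
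By induction $\alpha\ll x$, where $x(z)$ is the solution of
$$x=\frac{\sqrt\kappa\,z}{1-z}+\frac{6Mx^2}{1-2Mx},\qquad x(0)=0.$$
This series converges by the implicit function theorem and depends only on $M$ and $\kappa$. The lemma follows from $A\ll\mathsf A$. ∎

**Proof of Theorem C.** Suppose first that $X=G$. The space form is homogeneous, so by Lemma 3.1 every germ extends to a geodesic disc of a fixed radius. It therefore continues along every path, and the monodromy theorem gives a global extension. Harmonicity, constancy of the energy density and conformality persist by analyticity.

For a symmetric space, pass to the universal cover and decompose it. The Euclidean and noncompact factors are isometric to Lie groups with left-invariant metrics, by the Iwasawa decomposition. On a compact irreducible factor use the Cartan map $x\mapsto\operatorname{Ad}(s_x)$, where $s_x$ is the geodesic symmetry. This is a totally geodesic homothetic immersion into a unitary group, and it covers a closed analytic submanifold. The extension stays in that submanifold by analyticity, and it lifts by simple connectivity. ∎

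Now fix $G$ and $\kappa$, and take $\epsilon=-1$, so that $e=\kappa/p^2$. Let $\mathcal S$ be the set of solutions $A:\mathbb D\to V$ of (3.1) and (3.2), with the $C^\infty_{\rm loc}$ topology. The group $\operatorname{Aut}\mathbb D$ acts on $\mathcal S$ by $\gamma^*A=\gamma'\,(A\circ\gamma)$. Lemma 3.1 and this action bound all derivatives locally uniformly. Hence:

**Corollary 3.2.** *$\mathcal S$ is compact. Every formal solution at a point of $\mathbb D$ is the Taylor series of an element of $\mathcal S$.*

### 3.2. Algebraic families

Put $a_m=D^mA$. Let $\mathcal P$ be the polynomial ring in $z,\bar z$ and the components of the $a_m,\bar a_m$, regarded as variables. For $P\in\mathcal P$, let $P[A]$ be the resulting function on $\mathbb D$. Let $\mathcal P_{m,j}$ denote the scalar or vector-valued polynomials in the $a_i$ with $i<m$ and the $\bar a_i$ with $i<j$.

We have $\bar Da_0=0$ and $\bar Da_{m+1}=D\bar Da_m-R(a_0,\bar a_0)a_m$, where $R$ is the curvature tensor of $G$. By induction $\bar Da_m\in\mathcal P_{m,1}$. So $\partial$ and $\bar\partial$ act on $\mathcal P$ as derivations, compatibly with evaluation on actual or formal solutions of (3.1). They satisfy $\partial\mathcal P_{m,j}\subset\mathcal P_{m+1,j}$ and $\bar\partial\mathcal P_{m,j}\subset\mathcal P_{m,j+1}$. Differentiating $a_0\cdot\bar a_0=e$ gives the *higher Gauss equations*
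$$a_m\cdot\bar a_j=\partial^m\bar\partial^je+P_{m,j},\qquad P_{m,j}\in\mathcal P_{m,j}.\tag{3.3}$$

For $A\in\mathcal S$ let $I(A)=\{P\in\mathcal P:P[A]\equiv0\}$. This ideal is stable under $\partial$ and $\bar\partial$. Call $A'\in\mathcal S$ a *specialization* of $A$ if $I(A)\subset I(A')$.

**Lemma 3.3.** *For each $A\in\mathcal S$ there are $r\ge0$ and $g\in\mathcal P$, with $g[A]\not\equiv0$, having the following property. Let $Y$ be the set of jets $(z,a_0,a_1,\dots)$ of specializations of $A$ at points where $g\ne0$. Then $Y$ projects bijectively onto a semialgebraic subset of $\mathbb D\times V^{r+1}$, and every element of $\mathcal P$ is a semialgebraic function on it.*

*Proof.* We first show that every point $(z_1,a_0,a_1,\dots)$ with $z_1\in\mathbb D$ at which $I(A)$ vanishes is the jet of a specialization.

Formal solutions of (3.1) at $z_1$ correspond bijectively to their restrictions $f(z)$ to $\bar z=\bar z_1$. Moreover $a_m$ equals $f^{(m)}(z_1)$ plus a polynomial in lower derivatives and their conjugates. So there is a formal solution $A'$ of (3.1) with the given jet. If $P\in I(A)$, all derivatives of $P$ lie in $I(A)$, so $P[A']=0$ as a formal series. Taking $P=p^2a_0\cdot\bar a_0-\kappa$ gives (3.2). By Corollary 3.2, $A'\in\mathcal S$, and it is a specialization.

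Let $\rho$ be the maximum over $z$ of $\dim\operatorname{span}\{a_m[A](z):m\ge0\}$. Choose $a_{m_1},\dots,a_{m_\rho}$ whose Gram determinant $g$ satisfies $g[A]\not\equiv0$, and let $r=\max m_i$. Where $g[A]\ne0$, each $a_m$ is a linear combination of these vectors. For $m>r$, equation (3.3) expresses its inner products with them in terms of jets of order less than $m$. By Cramer's rule, $I(A)$ contains relations
$$p^{d_m}g\,a_m=\text{a polynomial in }z,\bar z\text{ and }a_i,\bar a_i\ (i<m),\qquad m>r.$$
On $Y$, therefore, every $a_m$ is a rational function of $z,a_0,\dots,a_r$ and their conjugates, with denominator a power of $pg$. Substitute these functions into $I(A)$. By the Hilbert basis theorem, finitely many of the resulting equations define $Y$ inside $\{|z|<1,\ g\ne0\}$. ∎

## 4. Making holomorphic differentials vanish

Call $\mathcal T\subset\mathcal S$ *admissible* if it is closed, invariant under $\operatorname{Aut}\mathbb D$, and satisfies:

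(∗) For each $A\in\mathcal T$ there is $W\in\mathcal P$, with $W[A]\not\equiv0$, such that every specialization $A'$ of $A$ with $W[A']\not\equiv0$ lies in $\mathcal T$.

A *rational differential* of degree $d\ge1$ on $\mathcal T$ is a continuous map $A\mapsto q_A\in\mathcal O(\mathbb D)$ with two properties:

* $q_{\gamma^*A}=(\gamma')^d\,(q_A\circ\gamma)$ for $\gamma\in\operatorname{Aut}\mathbb D$.
* For each $A\in\mathcal T$ one can choose $W$ in (∗), and $Q\in\mathcal P$, so that $q_{A'}=Q[A']/W[A']$ for all the specializations $A'$ in (∗).

**Proposition 4.1.** *Let $q$ be a rational differential on a nonempty admissible set $\mathcal T$. Then $\{A\in\mathcal T:q_A\equiv0\}$ is admissible and nonempty.*

*Proof.* Admissibility is immediate, since $q_A\equiv0$ means $Q\in I(A)$. We prove nonemptiness. Write $J^lq(z)=(z,q(z),\dots,q^{(l)}(z))\in\mathbb C^{l+2}$.

*Step 1: each $q_A$ satisfies an algebraic differential equation.* Fix $A\in\mathcal T$, with its $W$ and $Q$ and the set $Y$ of Lemma 3.3. Let $E_l(A)$ be the image of $Y\cap\{W\ne0\}$ under the map $(z,Q/W,\dots,\partial^l(Q/W))$. Then:

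1. $E_l(A)$ is semialgebraic, of real dimension at most $\dim Y$.
2. It contains $J^lq_A(z)$ for $z$ in a dense open set.
3. Each of its points is $J^lq_{A'}(z)$ for some $z$ and some $A'\in\mathcal T$ such that $q_{A'}$ satisfies every algebraic differential equation over $\mathbb C[z]$ that $q_A$ satisfies.

The third property holds because such an equation becomes an element of $I(A)$ after clearing powers of $W$.

By Lemma 2.1(a), the real Zariski closure of $E_l(A)$ contains the complex Zariski closure of $J^lq_A(\mathbb D)$. The latter therefore has dimension bounded independently of $l$. So $z,q_A,\dots,q_A^{(l)}$ are algebraically dependent for some $l$. Call the least such $l$ the *order* of $A$.

*Step 2: some $A\in\mathcal T$ has order $0$.* Choose $A_0\in\mathcal T$ of minimal order $l$, and suppose $l\ge1$. Let $F(z,y_0,\dots,y_l)$ be an irreducible polynomial with $F(J^lq_{A_0})\equiv0$. Let $\Delta(z,y_0,\dots,y_{l-1})\ne0$ be the resultant of $F$ and $\partial F/\partial y_l$ with respect to $y_l$.

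The set $Z=\{F=0,\ \Delta\ne0\}$ is a complex manifold of dimension $l+1$, locally a graph over $(z,y_0,\dots,y_{l-1})$. On it, $F(J^lq)=0$ is a nonsingular holomorphic ordinary differential equation. Put
$$\mathcal T'=\{A\in\mathcal T:F(J^lq_A)\equiv0\}.$$
This set is compact. By minimality of $l$, for every $A\in\mathcal T'$ the curve $J^lq_A$ is Zariski dense in $\{F=0\}$, and $\Delta(J^{l-1}q_A)\not\equiv0$.

Fix $z_0$ with $\Delta(J^{l-1}q_{A_0}(z_0))\ne0$, and define
$$T=\{(q_A(z_0),\dots,q_A^{(l-1)}(z_0)):A\in\mathcal T'\},\qquad\Omega=\{y\in\mathbb C^l:\Delta(z_0,y)\ne0\}.$$
The set $T$ is compact and meets $\Omega$, which is connected and unbounded. We get a contradiction by showing that $T\cap\Omega$ is open.

Let $y\in T\cap\Omega$ come from $A\in\mathcal T'$. The points of $E_l(A)\cap Z$ that are not interior to it in $Z$ form a semialgebraic set of real dimension less than $2(l+1)$. By Lemma 2.1(a), this set cannot contain an open piece of the Zariski dense curve $J^lq_A$. So there is $z_1\in\mathbb D$ such that $J^lq_A(z_1)$ is interior to $E_l(A)\cap Z$ in $Z$.

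Join $z_0$ to $z_1$ by a path in $\mathbb D$ that avoids the discrete zero set of $\Delta(J^{l-1}q_A)$. For $y'$ near $y$, take the solution of the differential equation with initial data $y'$ and with $l$-jet near $J^lq_A(z_0)$. By continuous dependence on initial data, it continues along the path, and its jet at $z_1$ lies in $E_l(A)\cap Z$. By property 3 and uniqueness, it agrees near $z_1$ with $q_{A'}$ for some $A'\in\mathcal T'$. Since $q_{A'}$ is holomorphic on all of $\mathbb D$, the two also agree near $z_0$. Hence $y'\in T$, as required.

*Step 3: the limit at infinity.* By Step 2, some $q_A$ is an algebraic function of $z$. It is therefore bounded near some $\zeta\in\partial\mathbb D$. Choose $\gamma_j\in\operatorname{Aut}\mathbb D$ with $\gamma_j(0)\to\zeta$. Then $\gamma_j\to\zeta$ and $\gamma_j'\to0$ locally uniformly, so $q_{\gamma_j^*A}\to0$. A subsequence of $\gamma_j^*A$ converges to some $A_\infty\in\mathcal T$, and $q_{A_\infty}\equiv0$. ∎

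## 5. Proof of Theorem B

Using Cartan maps, and copies of $U(1)$ for the Euclidean factor, we may assume that the target is $G=\prod U(n_i)\subset U(n)$ with the metric $\sum t_i\operatorname{tr}X_iY_i^*$, where $t_i>0$. By Theorem C it suffices to show that $\mathcal S$ is empty for every $\kappa>0$.

Here $\Gamma(X)Y=\frac12[X,Y]$ and $\bar A=-A^*$. By (3.1), Uhlenbeck's operators [U]
$$\nabla=\partial+\tfrac12(1-\lambda^{-1})A,\qquad\bar\nabla=\bar\partial+\tfrac12(1-\lambda)\bar A$$
commute. Aleman, Pacheco and Wood [APW] showed that finite uniton number is equivalent to boundedness of the pole order at $\lambda=0$ of the powers of $\nabla$. When that order is unbounded, we extract holomorphic differentials from the leading behaviour. The lattice arguments are modelled on Gérard and Levelt [GL].

### 5.1. The level

Put $N=2\cdot n!$, $c=(n-1)N$ and $\lambda=u^N$. For integers $k\ge0$ put $\theta_k=u^k\nabla$. Let $\mathbb F$ be the fraction field of $\{P[A]:P\in\mathcal P\}$. A *lattice* is a free $\mathbb F[[u]]$-submodule of rank $n$ in $\mathbb F((u))^n$. Let $\Lambda_0=\mathbb F[[u]]^n$.

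**Lemma 5.1.** *The operator $\theta=\theta_k$ preserves a lattice if and only if $\theta^mI=O(u^{-c})$ for all $m$, where $I$ is the identity matrix. In that case $\Lambda=\sum_{i<n}\theta^i\Lambda_0$ is the smallest $\theta$-stable lattice containing $\Lambda_0$, and $\Lambda\subset u^{-c}\Lambda_0$.*

*Proof.* We have $\theta(fv)=f\theta v+u^k(\partial f)v$. So $\Lambda_j=\sum_{i\le j}\theta^i\Lambda_0$ is the lattice generated by the columns of $I,\dots,\theta^jI$, and $\Lambda_j\subset u^{-jN}\Lambda_0$. Either hypothesis implies that $\Lambda_\infty=\bigcup\Lambda_j$ is a stable lattice.

The images $V_j$ of $\Lambda_j$ in the $n$-dimensional space $\Lambda_\infty/u\Lambda_\infty$ satisfy $V_{j+1}=V_j+\theta V_j$ and exhaust it. Hence $V_0\neq0$, and $V_{n-1}$ is the whole space. Nakayama's lemma gives $\Lambda_\infty=\Lambda_{n-1}$. ∎

The *level* of $A$ is the least $k\ge0$ for which these conditions hold; it is at most $N$. By the first condition, the level is invariant under $\operatorname{Aut}\mathbb D$. By the second, $\mathcal S_k=\{A:\text{level}\le k\}$ is closed and stable under specialization.

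For $k>0$ and $A\in\mathcal S_k$, the operator $\theta_k$ acts $\mathbb F$-linearly on $\Lambda/u\Lambda$. Let $\chi_A\in\mathbb F[x]$ be its characteristic polynomial.

**Lemma 5.2.** *If $A$ has level $k>0$, then $k\ge2$ and $\chi_A\ne x^n$.*

*Proof.* By the cyclic vector lemma [D, II.1.3] over $\mathbb F(\lambda)$, there is a basis $v,\nabla v,\dots,\nabla^{n-1}v$. Write $\nabla^nv=\sum_{i=1}^nb_i\nabla^{n-i}v$ and put
$$k'=\max\big(0,\ \max_i(-\operatorname{ord}_ub_i/i)\big).$$
This is an even integer, since $N$ divides the order of each nonzero $b_i$. The vectors $\theta_{k'}^iv$ with $i<n$ span a $\theta_{k'}$-stable lattice, so $k'\ge k>0$. On the reduction of this lattice modulo $u$, $\theta_{k'}$ acts by a companion matrix that is not nilpotent.

On any stable lattice, nilpotence modulo $u$ is equivalent to the powers of the operator tending to zero $u$-adically. This condition does not depend on the lattice. If $k<k'$, it would hold for $\theta_{k'}=u^{k'-k}\theta_k$. So $k=k'$, and $\theta_k$ is not nilpotent on $\Lambda/u\Lambda$. ∎

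**Lemma 5.3.** *Let $k\ge2$, $A\in\mathcal S_k$ and $\theta=\theta_k$. The coefficients of $\chi_A$ are holomorphic on $\mathbb D$. Let $\Sigma_A(z)$ be the set of roots of $\chi_A$ at $z$. A polynomial $P\in\mathbb C[x]$ vanishes on $\Sigma_A(z_0)$ if and only if*
$$\text{for all }j\ge0,\text{ the coefficients of the differential operator }P(\theta)^{nj}\text{ at }z_0\text{ are }O(u^{j-c}).\tag{5.1}$$

Note that (5.1) is a system of polynomial equations in the coefficients of $P$ and the jet of $A$ at $z_0$.

*Proof.* Let $\mathcal O\subset\mathcal A$ be the rings of holomorphic and real analytic germs at $z_0$, and let $\mathcal M=\operatorname{Frac}\mathcal O$. Solving a linear differential equation in $\bar z$ gives a frame $T\in GL_n(\mathcal A[[u]])$ with $\bar\nabla T=0$. Since $[\theta,\bar\nabla]=0$, the coefficients of $\theta$ in this frame lie in $\mathcal O((u))$.

In this frame put
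$$\Lambda^{\mathcal M}=\sum_{i<n}\theta^i\mathcal M[[u]]^n,\qquad\Lambda^{\mathcal O}=\Lambda^{\mathcal M}\cap\mathcal O((u))^n.$$
The powers of $\theta$ still have pole order at most $c$. So the proof of Lemma 5.1 shows that both modules are $\theta$-stable, and $\mathcal O[[u]]^n\subset\Lambda^{\mathcal O}\subset u^{-c}\mathcal O[[u]]^n$.

The finitely generated $\mathcal O$-module $\Lambda^{\mathcal O}/u\Lambda^{\mathcal O}$ embeds in $\Lambda^{\mathcal M}/u\Lambda^{\mathcal M}$. It spans that space over $\mathcal M$, as one sees by discarding positive powers of $u$ and clearing denominators. Since $\mathcal O$ is a discrete valuation ring, it is free of rank $n$. By Nakayama's lemma, $\Lambda^{\mathcal O}$ is free of rank $n$ over $\mathcal O[[u]]$.

Let $L$ be the $\mathcal A[[u]]$-span of $\Lambda^{\mathcal O}$. Then $\mathcal A[[u]]^n\subset L\subset u^{-c}\mathcal A[[u]]^n$, and in a basis of $\Lambda^{\mathcal O}$,
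$$\theta=u^k\partial+B(z,u),\qquad B\in M_n(\mathcal O[[u]]).$$
Over $(\operatorname{Frac}\mathcal A)[[u]]$, both $L$ and $\Lambda$ generate the smallest stable lattice containing the standard one. Hence $\chi_A=\det(x-B(z,0))$, which is holomorphic.

Let $B_0=B(z_0,0)$, and let $\mathfrak m=(u,z-z_0,\bar z-\bar z_0)\subset\mathcal A[[u]]$. Since $k\ge2$, the operator $\theta-B_0$ maps $\mathfrak m^jL$ into $\mathfrak m^{j+1}L$ for every $j$. So does $P(\theta)-P(B_0)$.

If $P$ vanishes on $\Sigma_A(z_0)$, then $P(B_0)^n=0$, so $P(\theta)^{nj}L\subset\mathfrak m^jL$. Thus $(P(\theta)^{nj}v)(z_0)=O(u^{j-c})$ for every $v\in\mathcal A^n$, which is (5.1).

Conversely, (5.1) gives $(P(\theta)^{nj}v)(z_0)=O(u^{j-2c})$ for all $v\in L$. For $j>2c$ this lies in $uL|_{z_0}$. So $P(B_0)^{nj}=0$, and $P$ vanishes on $\Sigma_A(z_0)$. ∎

### 5.2. Reduction to level zero

Suppose $\mathcal S\ne\emptyset$, and let $k$ be the least level that occurs. Assume $k>0$. For $A\in\mathcal S_k$ let $\pi_A\in\mathbb F[x]$ be the monic squarefree part of $\chi_A$. Its coefficients are meromorphic and locally bounded, hence holomorphic. Its set of roots at each $z$ is $\Sigma_A(z)$, and this set has $\deg\pi_A$ elements outside a discrete set. Put
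$$\nu=\min_{A\in\mathcal S_k}\deg\pi_A,\qquad\mathcal T=\{A\in\mathcal S_k:\deg\pi_A=\nu\}.$$
On $\mathcal T$ write $\pi_A=x^\nu+q_{1,A}x^{\nu-1}+\dots+q_{\nu,A}$. We claim that $\mathcal T$ is admissible and that $q_i$ is a rational differential of degree $i$.

*Equivariance.* We have $\theta^{\gamma^*A}(v\circ\gamma)=\gamma'\,(\theta^Av)\circ\gamma$. Hence $\Sigma_{\gamma^*A}(z)=\gamma'(z)\Sigma_A(\gamma(z))$.

*Closedness and continuity.* Let $A_j\to A$ with $A_j\in\mathcal T$, and let $z_j\to z$. Then $A\in\mathcal S_k$. Rescale $\pi_{A_j}(z_j)\in\mathbb C[x]$ to have norm one. Any subsequential limit is a nonzero polynomial of degree at most $\nu$, and it vanishes on $\Sigma_A(z)$ by Lemma 5.3. So $\deg\pi_A\le\nu$, and $A\in\mathcal T$ by minimality.

If $\Sigma_A(z)$ has $\nu$ elements, that limit is a multiple of $\pi_A(z)$, so $\pi_{A_j}(z_j)\to\pi_A(z)$. Thus $\pi_{A_j}\to\pi_A$ locally uniformly outside a discrete set. By the maximum principle the convergence is locally uniform on $\mathbb D$.

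*Rationality.* Given $A\in\mathcal T$, write $q_{i,A}=Q_i[A]/W[A]$ with $Q_i,W\in\mathcal P$. Substitute $W,Q_1,\dots,Q_\nu$ for the coefficients of $P$ in the polynomial equations (5.1). By Lemma 5.3 the results lie in $I(A)$. So for every specialization $A'$, the polynomial $W[A']x^\nu+\sum Q_i[A']x^{\nu-i}$ vanishes on $\Sigma_{A'}$ at every point. If $W[A']\not\equiv0$, minimality of $\nu$ gives $A'\in\mathcal T$ and $q_{i,A'}=Q_i[A']/W[A']$.

This proves the claim. Applying Proposition 4.1 to $q_1,\dots,q_\nu$ in turn gives $A\in\mathcal T$ with $\chi_A=x^n$. This contradicts Lemma 5.2. Hence some $A\in\mathcal S$ has level zero.

### 5.3. Level zero is impossible

For such an $A$ and $\lambda\in\mathbb C^*$, solve
$$\Phi^{-1}d\Phi=\tfrac12(1-\lambda^{-1})A\,dz+\tfrac12(1-\lambda)\bar A\,d\bar z,\qquad\Phi|_{z=0}=I.$$
The solution is block diagonal, real analytic in $z$, holomorphic in $\lambda$, and unitary for $|\lambda|=1$.

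We have $\bar\partial^l\partial^m\Phi=\Phi\,\bar\nabla^l\nabla^mI$. At $z=0$ this has a pole of order at most $n-1$ in $\lambda$, by Lemma 5.1. By analyticity, $\Phi$ has a pole of order at most $n-1$ at $\lambda=0$ for every $z$.

The function $\det\Phi$ has no zeros on $\mathbb C^*$ and has winding number zero. It is therefore holomorphic and nonzero at $\lambda=0$. So $\Phi^{-1}$ has a pole of order at most $(n-1)^2$. Since $\Phi=(\Phi^{-1})^*$ on $|\lambda|=1$, $\Phi$ is a Laurent polynomial of bounded degree.

Lemma 2.3, applied to each block, gives finite-dimensional holomorphic maps $f_i$ with
$$\sum4t_i\,\partial\bar\partial\log|f_i|^2=|A|^2=\kappa/p^2.$$
This contradicts Corollary 2.2 and proves Theorem B. ∎

## 6. Proof of Theorem A for $\mathbb{CP}^n$

The following notation serves for both targets. A map into $\mathbb{CP}^n$ or $\mathbb{CH}^n$ is a line subbundle $L$ of the trivial bundle $\mathbb C^{n+1}$ or $\mathbb C^{n,1}$, negative in the second case. Let $E=L^\perp$. We give $L$ and $E$ positive definite metrics, changing the sign on $L$ if necessary.

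Let $D$ be the connection on $L\oplus E$ obtained by projection. Then
$$\partial=D+b+c,\qquad\bar\partial=\bar D\mp(b^*+c^*),\qquad b\in\operatorname{Hom}(L,E),\quad c\in\operatorname{Hom}(E,L),$$
with the upper sign for $\mathbb{CP}^n$. The maps $b$ and $c$ are the $(1,0)$ and $(0,1)$ parts of $\partial\varphi$, and $D$ induces the Levi-Civita connection. Harmonicity means $\bar Db=\bar Dc=0$, and conformality means $cb=0$.

Scale the target metric so that $|\partial\varphi|^2=|b|^2+|c|^2=e$. The cosine of the Kähler angle is $(|b|^2-|c|^2)/e$.

Now let the target be $\mathbb{CP}^n$. Theorem B excludes $K<0$. If $K>0$, each germ of the surface extends to the round sphere by Theorem C, and [BO], [BJRW] give case (1).

Suppose $K=0$. By Theorem C we may assume that $\varphi$ is defined on $\mathbb C$, with $|b|^2+|c|^2=1$. For $|\lambda|=1$ consider the unitary connection
$$\partial+(\lambda^{-1}-1)b=D+\lambda^{-1}b+c,\qquad\bar\partial-(\lambda-1)b^*=\bar D-\lambda b^*-c^*.$$
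Its curvature is independent of $\lambda$, by harmonicity and $[b,c^*]=[c,b^*]=0$. It vanishes at $\lambda=1$, so the connection is flat. The same holds with $b$ and $c$ exchanged.

Integrate both families and apply Lemma 2.3. We obtain entire Hilbert space valued maps $f_1,f_2$ with
$$\partial\bar\partial\log|f_1|^2=|b|^2,\qquad\partial\bar\partial\log|f_2|^2=|c|^2.$$

The rest follows the proof of Cramér's theorem on factors of a Gaussian. After multiplying $f_1$ by an entire function without zeros, $|f_1|^2|f_2|^2=\exp|z|^2$. Polarization gives
$$\langle f_1(z),f_1(w)\rangle\,\langle f_2(z),f_2(w)\rangle=\exp(z\bar w).$$
Neither factor vanishes. Keeping this identity, we can normalize so that $|f_i(0)|=1$ and $\langle f_i(z),f_i(0)\rangle=1$. Then $|f_i|\ge1$ for both $i$, and so $|f_1|^2\le\exp|z|^2$.

Write $\langle f_1(z),f_1(\bar w)\rangle=\exp g(z,w)$ with $g$ entire. Then $\operatorname{Re}g\le(|z|^2+|w|^2)/2$, so $g$ is a polynomial of degree at most two by the Borel–Carathéodory inequality. Hence $|b|^2=\partial_z\partial_wg$ is constant, and so is the Kähler angle. The results of [O] and [K1] quoted in the introduction give case (2). ∎

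## 7. Proof of Theorem A for $\mathbb{CH}^n$

Identify $\mathbb{CH}^n$ with its Iwasawa group, on which the metric and the complex structure are left-invariant. Then $|b|^2$, $|c|^2$ and $q_r:=c\,D^rb$ are given by elements of $\mathcal P$. Complex conjugation of $\mathbb C^{n,1}$ is a symmetry that exchanges the roles of $b$ and $c$.

### 7.1. The Gauss equation

The identity $[\partial,\bar\partial]=0$ gives
$$[D,\bar D]_L=|b|^2-|c|^2,\qquad[D,\bar D]_E=c^*c-bb^*.\tag{7.1}$$
A minimal surface in $\mathbb{CH}^n$ has $K<0$. So by Theorem C we may assume that $\varphi$ is defined on $\mathbb D$, with $e=\kappa/p^2$ and $cb=0$.

Put $\hat D=D-\partial\log e$. The pair $(\hat Db,\hat Dc)$ is the second fundamental form evaluated on $(\partial,\partial)$. From (7.1) and $\partial\bar\partial\log e=2e/\kappa$ we get
$$\bar D\hat Db=(2|b|^2-|c|^2-2e/\kappa)\,b,\qquad\bar D\hat Dc=(2|c|^2-|b|^2-2e/\kappa)\,c.\tag{7.2}$$
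Applying $\bar\partial$ to $\langle\hat Db,b\rangle+\langle\hat Dc,c\rangle=0$ gives the Gauss equation
$$|\hat Db|^2+|\hat Dc|^2=(2/\kappa-2)e^2+6|b|^2|c|^2.\tag{7.3}$$
Since $4|b|^2|c|^2\le e^2$, we have $\kappa\le4$. If $\kappa=4$, the right side of (7.3) equals $-\frac32(|b|^2-|c|^2)^2$, so the surface is totally geodesic and totally real.

Let $\mathcal S^0=\{A\in\mathcal S:q_0\equiv0\}$ be the admissible set of conformal solutions.

### 7.2. The possible curvatures

**Lemma 7.1.** *Let $\mathcal T\subset\mathcal S^0$ be nonempty and admissible. Then either $\kappa=4$, or else $\kappa=1$ and $\mathcal T$ contains a solution with $b\equiv0$ or $c\equiv0$.*

*Proof. Step 1: an isotropic solution.* Suppose $q_0,\dots,q_{r-1}$ vanish identically. For $v\in\operatorname{Hom}(L,E)$ with $cv=0$, (7.1) gives $[D,\bar D]v\in\operatorname{span}(v,b)$. By induction,
$$\bar DD^jb\in\operatorname{span}(b,\dots,D^{j-1}b)\qquad(j\le r).\tag{7.4}$$
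So $q_r$ is holomorphic. It transforms as a differential of degree $r+2$, because the lower order terms in its transformation law are multiples of $q_0,\dots,q_{r-1}$. Applying Proposition 4.1 repeatedly, we find that
$$\mathcal T^{\rm iso}=\{A\in\mathcal T:q_0\equiv\dots\equiv q_{n-1}\equiv0\}$$
is nonempty, closed and invariant.

Take $A\in\mathcal T^{\rm iso}$. Work near a generic point, which we move to $0$. There $E_+=\sum_{j<n}(D^jb)L$ is a $D$-stable subbundle of $E$ on which $c$ vanishes. Thus $(D^ic)(D^jb)=0$ for all $i,j$, a condition symmetric in $b$ and $c$. By (7.4), $E_+$ is also $\bar D$-stable. Its orthogonal complement $E_-$ in $E$ is therefore parallel, and $c^*L\subset E_-$, $b^*E_-=0$.

Choose $\bar D$-holomorphic frames $f$ of $\det E_-$ and $\sigma$ of $L$. Since $\bar\partial=\bar D+b^*+c^*$, the maps
$$f,\qquad f\wedge\sigma,\qquad f\wedge\sigma\wedge b\sigma$$
into exterior powers of $\mathbb C^{n,1}$ are holomorphic. Up to sign, their Hermitian squares are
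$$F_0=|f|^2,\qquad F_1=F_0|\sigma|^2,\qquad F_2=F_1^2|b|^2/F_0.$$
Hence each $F_i$ has *finite rank*: its polarization $F_i(z,w)$, with $w=\bar z$ on the diagonal, is a finite sum of products $\alpha(z)\beta(w)$. By (7.1),
$$-\partial\bar\partial\log F_0=|c|^2,\qquad-\partial\bar\partial\log F_1=|b|^2.\tag{7.5}$$

*Step 2: an isotropic solution with constant angle.* By (7.5), we can rescale $\sigma$ so that
$$F_0(z,w)F_1(z,w)=(1-zw)^\kappa.$$
Let $\mathcal V_i\subset\mathbb C\{w\}$ be the finite-dimensional span of the germs $F_i(z,\cdot)$. Since $\mathbb C\{w\}$ has no zero divisors, multiplication defines a morphism $\mathbb P\mathcal V_0\times\mathbb P\mathcal V_1\to\mathbb P(\mathcal V_0\mathcal V_1)$. It pulls $\mathcal O(1)$ back to the ample bundle $\mathcal O(1,1)$, so it has finite fibres.

The algebraic set of triples $(z,[v_0],[v_1])$ with $v_0v_1$ proportional to $(1-zw)^\kappa$ therefore has finite fibres over $z$. So $[F_0(z,\cdot)]$ is an algebraic function of $z$. In a representation of minimal length
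$$\frac{F_0(z,w)}{F_0(z,0)F_0(0,w)}=\sum\alpha_i(z)\beta_i(w),$$
the $\alpha_i$ are thus algebraic. By Hermitian symmetry, so are the $\beta_i$.

By (7.5), the function $y=|c|^2/e:\mathbb D\to[0,1]$ satisfies a nontrivial polynomial equation $P(z,\bar z,y)=0$. This holds near $0$, hence on $\mathbb D$. We may assume that $p$ does not divide $P$. Choose $\zeta\in\partial\mathbb D$ with $P(\zeta,\bar\zeta,\cdot)\not\equiv0$. The cluster set of $y$ at $\zeta$ is finite and connected, so $y$ has a limit at $\zeta$. Moving the base point to $\zeta$ and passing to a limit gives a solution in $\mathcal T^{\rm iso}$ with $y$ constant.

*Step 3: the constants.* For this solution write $|b|^2=m/p^2$ and $|c|^2=m'/p^2$, where $m+m'=\kappa$. Suppose $m>0$. By (7.5),
$$F_2=p^{\,2m-m'-2}|h|^2$$
with $h$ holomorphic and nowhere zero. For $a<0$, all diagonal Taylor coefficients of $(1-zw)^a$ are nonzero, so it has infinite rank. Hence $2m-m'\ge2$. By symmetry, $m'>0$ implies $2m'-m\ge2$.

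If $mm'>0$, adding these gives $\kappa\ge4$, so $\kappa=4$. If $mm'=0$, we get $\kappa\ge1$, while (7.3) gives $\kappa\le1$. ∎

Applying the lemma to $\mathcal S^0$ gives $\kappa\in\{1,4\}$. It remains to treat $\kappa=1$.

### 7.3. Complex geodesics are isolated

**Lemma 7.2.** *If $\kappa=1$, the set $\mathcal T^*=\{A\in\mathcal S^0:|b|^2|c|^2\not\equiv0\}$ is closed.*

*Proof.* Suppose $A_j\in\mathcal T^*$ converge to $A\notin\mathcal T^*$. By analyticity and symmetry we may assume that $c\equiv0$ for $A$. By (7.3), $A$ is a complex geodesic. So, after an isometry, $L$ is spanned by $\sigma=(1,z,0,\dots,0)$, and $E=bL\oplus\mathbb C^{n-1}$ with the trivial connection on the last summand.

By (7.3), $|\hat Db_j|$ and $|\hat Dc_j|$ are at most $\sqrt{6e}\,|c_j|$. Hence $y_j=|c_j|^2/e$ satisfies $|\partial y_j|\le\sqrt{6e}\,y_j$. Put $\varepsilon_j=|c_j(0)|$, so that $\varepsilon_j\to0$. By Gronwall's inequality, $\varepsilon_j>0$, and both $c_j/\varepsilon_j$ and $\hat Db_j/\varepsilon_j$ are locally uniformly bounded. By (7.2), they satisfy
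$$\bar D(c_j/\varepsilon_j)=0,\qquad\bar D(\hat Db_j/\varepsilon_j)=-3\varepsilon_j|c_j/\varepsilon_j|^2b_j.$$

The connections converge smoothly in the left-invariant frame. By elliptic estimates, a subsequence of these sections converges in $C^\infty_{\rm loc}$ to $\bar D$-holomorphic sections $\tilde c$ and $\beta$ along the limit map, with $|\tilde c(0)|=1$. The identities $c_jb_j=0$, $\langle\hat Db_j,b_j\rangle=-\langle\hat Dc_j,c_j\rangle$ and (7.3) give in the limit
$$\tilde c\,b=0,\qquad\langle\beta,b\rangle=0,\qquad|\beta|^2+|\hat D\tilde c|^2=6e|\tilde c|^2.$$

So $\tilde c=\xi(z)\otimes\sigma$ and $\beta\sigma=\eta(z)$, where $\xi$ and $\eta$ are holomorphic with values in $(\mathbb C^{n-1})^*$ and $\mathbb C^{n-1}$, and $\xi\not\equiv0$. We have $|\sigma|^2=p$, $D\sigma=-(\bar z/p)\sigma$ and $e=p^{-2}$. The last identity becomes
$$|\eta|^2+|p\,\xi'-3\bar z\,\xi|^2=6|\xi|^2.$$
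By Lemma 2.1, applied to $(z,\xi,\xi',\eta)$, this also holds at a point with $|z|=1$ and $\xi\ne0$. There it reads $|\eta|^2+9|\xi|^2=6|\xi|^2$, a contradiction. ∎

Let $\kappa=1$. By Lemma 7.2, $\mathcal T^*$ is admissible, with $W=|b|^2|c|^2$ in (∗). By Lemma 7.1 it must be empty. Every conformal solution therefore has $|b||c|\equiv0$, and by (7.3) it is a complex geodesic. Together with the case $\kappa=4$, this gives case (3) and completes the proof of Theorem A. ∎

## References

[ALL] C. Arezzo, C. Li, A. Loi, *Gromov–Hausdorff limits and holomorphic isometries*, arXiv preprint, June 2023.

[APW] A. Aleman, R. Pacheco, J. C. Wood, *Harmonic maps and shift-invariant subspaces*, arXiv:1812.09379.

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BJRW] J. Bolton, G. R. Jensen, M. Rigoli, L. M. Woodward, *On conformal minimal immersions of $S^2$ into $\mathbb{CP}^n$*, Math. Ann. 279 (1988), 599–620.

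[BO] S. Bando, Y. Ohnita, *Minimal 2-spheres with constant curvature in $P_n(\mathbb C)$*, J. Math. Soc. Japan 39 (1987), 477–487.

[Br] R. L. Bryant, *Minimal surfaces of constant curvature in $S^n$*, Trans. Amer. Math. Soc. 290 (1985), 259–271.

[C] E. Calabi, *Isometric imbedding of complex manifolds*, Ann. of Math. 58 (1953), 1–23.

[D] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, Springer, 1970.

[GL] R. Gérard, A. H. M. Levelt, *Invariants mesurant l'irrégularité en un point singulier des systèmes d'équations différentielles linéaires*, Ann. Inst. Fourier 23 (1973).

[H] D. Hulin, *Sous-variétés complexes d'Einstein de l'espace projectif*, Bull. Soc. Math. France 124 (1996).

[HY] X. Huang, Y. Yuan, *Submanifolds of Hermitian symmetric spaces*, in Analysis and Geometry, Springer, 2015.

[JJ] X. Jiao, Z. Jie, *Strongly isotropic minimal two-spheres of constant curvature in complex hyperquadrics and quaternionic projective spaces*, arXiv:2612.03726.

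[K1] K. Kenmotsu, *On minimal immersions of $\mathbb R^2$ into $P^n(\mathbb C)$*, J. Math. Soc. Japan 37 (1985).

[K2] K. Kenmotsu, *On Veronese–Borůvka spheres*, Arch. Math. (Brno) 33 (1997), 37–40.

[KM] K. Kenmotsu, K. Masuda, *On minimal surfaces of constant curvature in two-dimensional complex space form*, J. Reine Angew. Math. 523 (2000).

[O] Y. Ohnita, *Minimal surfaces with constant curvature and Kähler angle in complex space forms*, Tsukuba J. Math. 13 (1989), 191–207.

[PR] R. Pacheco, M. Ur Rehman, *Constantly curved minimal immersions of the two-sphere in unitary groups*, arXiv:2609.12962.

[PS] A. Pressley, G. Segal, *Loop Groups*, Oxford University Press, 1986.

[S] G. Segal, *Loop groups and harmonic maps*, in Advances in Homotopy Theory, Cambridge University Press, 1989.

[U] K. Uhlenbeck, *Harmonic maps into Lie groups (classical solutions of the chiral model)*, J. Differential Geom. 30 (1989), 1–50.
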